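\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,hyperref}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\ls}{\frac{\lambda_s}{\lambda}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SPAN}{span}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Blowup rates for the critical ZK equation]{The possible blowup rates near the ground state for the critical Zakharov--Kuznetsov equation}
\author{Claude}
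\date{Autonomous unpublished manuscript}

\begin{abstract}
For the mass critical generalized Korteweg-de Vries equation, Martel and Pilod showed that a soliton can concentrate at a finite point with a continuum of rates, and they asked which rates are possible in the energy space. We answer this question near the ground state for the two-dimensional counterpart, the cubic Zakharov--Kuznetsov equation.

Consider any $H^1$ solution whose mass is close to that of the ground state and which blows up at a finite time $T$. No decay or symmetry is assumed. We prove that its scale $\lambda(t)$ is an $H^1$ function of time and satisfies
\[
\int^T\Big(\int^t \dot\lambda^2/\lambda\Big)^2dt<\infty .
\]
It follows that $(T-t)^{1/2}\|\nabla u(t)\|_{L^2}\to\infty$ and that the bubble escapes to infinity. Thus finite point blowup does not occur. The rest of the solution converges in $L^2$.

Conversely, every law with these two properties which is bounded below by some power of $T-t$ is realized by a solution. No numerical spectral information is used.
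\end{abstract}
\maketitle

\section{Introduction}

\subsection{Problem setting}
This article concerns the cubic Zakharov--Kuznetsov equation (ZK)
\begin{equation}\label{ZK}
\partial_tu+\partial_1(\Delta u+u^3)=0,\qquad x=(x_1,x_2)\in\RR^2 .
\end{equation}
Its Cauchy problem is locally well-posed in $H^1$, with persistence of regularity \cite{LP}. The mass $M(u)=\int u^2$ and the energy $E(u)=\frac12\int|\nabla u|^2-\frac14\int u^4$ are conserved, and the scaling $u\mapsto\lambda u(\lambda^3t,\lambda x)$ preserves the mass. If the maximal time $T$ is finite, the local theory and scaling give $\|\nabla u(t)\|_{L^2}\gtrsim(T-t)^{-1/3}$.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^3=Q$, and set
\[
Q_{\lambda,X}(x)=\frac1\lambda Q\Big(\frac{x-X}\lambda\Big).
\]
This profile travels along the $x_1$-axis with speed $\lambda^{-2}$. Solutions with $\|u\|_{L^2}<\|Q\|_{L^2}$ are global \cite{We83}. A bubble of scale $(T-t)^\nu$ converges to a finite point if $\nu<\frac12$, and goes to infinity otherwise.

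The one-dimensional counterpart of \eqref{ZK} is the quintic generalized Korteweg-de Vries equation (gKdV). There, localized data close to the soliton can only blow up with $\nu=1$ \cite{MMR1}, while slowly decaying tails give every $\nu\geq\frac12$ \cite{MMR3,Ma}. Martel and Pilod discovered blowup at a finite point, first with $\nu=\frac25$ \cite{MP24} and then with every $\nu\in(\frac37,\frac12)$ \cite{MP26}. In \cite[Section 1.3]{MP26} they ask which exponents are possible in $H^1$, whether oscillating rates exist, and what can be said about the residue of a general blowup solution.

For \eqref{ZK}, progress came in three stages. First, Farah, Holmer, Roudenko and Yang \cite{FHRY} proved blowup in finite or infinite time for negative energy and slightly supercritical mass. From simulations, Klein, Roudenko and Stoilov \cite{KRS} conjectured that blowup takes place at spatial infinity, with $\nu=\frac12$.

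Second, Chen, Lan and Yuan \cite{CLY} and Bozgan, Ghoul, Masmoudi and Yang \cite{BGMY} classified the flow for data close to $Q$ with strong decay on the right. In this class the only exponent is $\nu=1/(3-c)$, where $c\approx1.66$ is defined in \eqref{defc}.

Third, Bozgan \cite{Bo} used explicit tails to construct the laws $(T-t)^\nu$ for $\nu>\frac12$, and $(T-t)^{1/2}|\log(T-t)|^{-q}$ for $q>\frac12$. He excluded $\nu=\frac12$ under additional assumptions on the tail and on the radiation.

To our knowledge, for general $H^1$ data near the ground state, no improvement of the exponent $\frac13$ was available, and the existence of finite point blowup was open.

\subsection{Main results}
We call $\mu$ an \emph{admissible law} if, for some $t_0<T$,
\begin{equation}\label{adm}
\mu\in H^1(t_0,T),\quad \mu>0\ \text{on }[t_0,T),\quad\mu(T)=0,\quad
\int_{t_0}^T\Big(\int_{t_0}^t\frac{\dot\mu^2}{\mu}\,dt'\Big)^2dt<\infty .
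\end{equation}

\begin{theorem}\label{th1}
There exists $\alpha_0>0$ with the following property. Let $u$ be an $H^1$ solution of \eqref{ZK} with $\|u\|_{L^2}\le\|Q\|_{L^2}+\alpha_0$ which blows up at a time $T<\infty$. Then, after possibly replacing $u$ by $-u$, we have for $t$ close to $T$
\[
u(t)=Q_{\lambda(t),X(t)}+r(t),
\]
where $\lambda$ is an admissible law and the following hold as $t\uparrow T$.
\begin{enumerate}
\item[(i)] $\lambda(t)\|\nabla u(t)\|_{L^2}\to\|\nabla Q\|_{L^2}$. In particular,
\begin{equation}\label{lower}
(T-t)^{\frac12}\|\nabla u(t)\|_{L^2}\to\infty,\qquad\int^T\frac{dt}{(T-t)^2\|\nabla u(t)\|_{L^2}^2}<\infty .
\end{equation}
\item[(ii)] $X_1(t)\to+\infty$.
\item[(iii)] $\int^T\|\nabla r(t)\|_{L^2}^4dt<\infty$, and $r(t)$ converges strongly in $L^2(\RR^2)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th2}
Let $\mu$ be an admissible law such that $\mu(t)\geq(T-t)^N$ near $T$, for some $N\in\mathbb N$. For any $\alpha>0$, there exist $t_0<T$ and a solution $u\in C([t_0,T);H^1)$ of \eqref{ZK} such that $\|u\|_{L^2}\le\|Q\|_{L^2}+\alpha$ and
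\[
\lim_{t\uparrow T}\mu(t)\|\nabla u(t)\|_{L^2}=\|\nabla Q\|_{L^2}.
\]
\end{theorem}

For regular laws, the two theorems reduce to a single integral test.

\begin{corollary}\label{cor}
Let $\mu>0$ tend to $0$ as $t\uparrow T$, with $|\dot\mu|\lesssim\mu/(T-t)$. A solution with $\|u\|_{L^2}\le\|Q\|_{L^2}+\alpha_0$ and $\|\nabla u(t)\|_{L^2}\sim\|\nabla Q\|_{L^2}/\mu(t)$ exists if and only if
\[
\int^T\frac{\mu(t)^2}{(T-t)^2}\,dt<\infty .
\]
\end{corollary}
\begin{proof}
Necessity is \eqref{lower}. Conversely, the assumptions give $\dot\mu\in L^2$ and $\mu\geq(T-t)^N$ for some $N$. They also give $\int^t\dot\mu^2/\mu\lesssim\int^t\mu\,(T-t')^{-2}dt'$, which belongs to $L^2(dt)$ by Hardy's inequality. Thus Theorem \ref{th2} applies.
\end{proof}

\begin{remark}
The possible exponents are therefore exactly $\nu>\frac12$, and the condition $q>\frac12$ of \cite{Bo} is necessary. In this mass range, the conjecture of \cite{KRS} holds for the location of the blowup, while the rate $(T-t)^{-1/2}$ never occurs. Rates oscillating between two powers $\frac12<\nu_1<\nu_2$ do occur: take $\mu=(T-t)^{\nu(t)}$ with
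\[
\nu(t)=\tfrac12(\nu_1+\nu_2)+\tfrac12(\nu_2-\nu_1)\sin\log|\log(T-t)| .
\]
\end{remark}

\subsection{Open problems}
Our results concern \eqref{ZK}. They do not settle the questions of \cite{MP26} for gKdV itself. The following also remain open.
\begin{enumerate}
\item Can the assumption $\mu\geq(T-t)^N$ be removed? It is the only gap between Theorems \ref{th1} and \ref{th2}, and it is used only in \eqref{trace}.
\item Does finite point blowup occur for \eqref{ZK} at large mass, for instance along an excited state?
\item Which laws are possible for the critical ZK equation in higher dimensions?
\end{enumerate}

\subsection{Sketch of the proof}
We subtract from $u$ the small global solution $\Theta$ issued from $u-Q_{\lambda,X}$ at a late time. Let $f(t)$ be the average of $\Theta$ under the bubble, and let $\sigma=X_1$. At leading order, for some constants $\kappa_0,\kappa_1>0$ and an auxiliary quantity $\cE$, the parameters obey
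\begin{equation}\label{formal}
\kappa_1\dot\lambda+\cE=\kappa_0\frac f\lambda,\qquad\dot\cE=(2-c)\kappa_1\frac{\dot\lambda^2}\lambda,\qquad\dot\sigma=\frac1{\lambda^2}.
\end{equation}
Since $\Theta$ is bounded in $H^1$, one expects the trace inequality $\int f^2d\sigma<\infty$, that is, $f/\lambda\in L^2(dt)$. Moreover, \eqref{formal} gives
\[
\frac d{dt}(\lambda\cE)=\kappa_0\dot\lambda\frac f\lambda-(c-1)\kappa_1\dot\lambda^2 .
\]
As $1<c<2$, both $\dot\lambda$ and $\cE$ belong to $L^2(dt)$, and this is \eqref{adm}. The dimension enters as follows. For gKdV the background drives $d\sqrt\lambda/d\sigma$, so $\lambda$ can vanish at a finite distance. Here it drives $d\log\lambda/d\sigma$.

The main task is to justify \eqref{formal} for an arbitrary $H^1$ background, with no prior knowledge of $\lambda$. In Section \ref{S2} we prove local decay for the linearized flow. The key point is an analytic proof that there are no embedded eigenvalues. Section \ref{S3} states the precise form of \eqref{formal}, which is proved in Sections \ref{S4}--\ref{S6}. In Section \ref{S7} we deduce Theorem \ref{th1}. For Theorem \ref{th2}, we use $f$ as a feedback control and apply the Schauder theorem.

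\subsection{Related results}
Splitting off a background solution, and the corrector $R$ below, come from \cite{MMR3,MP24,MP26} and, for ZK, from \cite{Bo}. The system \eqref{formal} appears in \cite{Bo} for explicit tails, together with the observation that $\nu=\frac12$ conflicts with a square integrable trace. Weights growing exponentially in the original space variable are used in \cite{Ma,Bo}. Our monotonicity formulas descend from \cite{Ka,Me}.

Earlier works on ZK solitons rely on a virial coercivity property checked with a computer \cite{CMPS,FHRY,BGMY,HR}. We work instead in exponentially weighted spaces, following Pego and Weinstein \cite{PW}. The proof of Lemma \ref{noeig} borrows two ideas from the theory of Schr\"odinger operators: the use of an irreducible characteristic curve \cite{KV}, and superexponential decay followed by a Carleman estimate \cite{FH}. It is carried out in the symmetric coordinates of \cite{GH}.

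\subsection{Notation}
We write $(f,g)=\int fg$, $\|\cdot\|=\|\cdot\|_{L^2}$ and $y_1^\pm=\max(\pm y_1,0)$. We set
\[
V=3Q^2,\qquad L=-\Delta+1-V,\qquad\Lambda=1+y\cdot\nabla .
\]
Recall that $|\partial^\alpha Q|\lesssim e^{-|y|}$. Fix $a=\frac1{20}$ and define
\[
\|f\|_{H^k_a}=\|e^{ay_1}f\|_{H^k},\qquad\|f\|^2_{L^2_\sol}=\int f^2e^{-\frac{|y|}6},\qquad\|f\|_{H^1_\sol}=\|f\|_{L^2_\sol}+\|\nabla f\|_{L^2_\sol},
\]
with $L^2_a=H^0_a$. The notation $A\approx B$ means $A\lesssim B\lesssim A$.

\section{The linearized flow}\label{S2}

\subsection{The linearized operator}
We use the following known facts.

\begin{lemma}\label{known}
\begin{enumerate}
\item[(i)] {\rm(\cite{Kw,We85})} We have $\ker L=\SPAN(\partial_1Q,\partial_2Q)$, $L\Lambda Q=-2Q$ and $(Q,\Lambda Q)=0$. If $f\in H^1$ and $(f,Q)=0$, then $(Lf,f)\geq0$, with equality only on $\SPAN(\Lambda Q,\partial_1Q,\partial_2Q)$.
\item[(ii)] {\rm(\cite[Section 2.2]{CLY})} There is a radial function $R$ with $LR=V$ and $|\partial^\alpha R|\lesssim e^{-|y|/3}$. There is a smooth function $P$, even in $y_2$, such that
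\[
\partial_1LP=\Lambda Q,\qquad(P,Q)=\frac14\int_\RR F^2,\qquad\text{where }F(y_2)=\int_\RR\Lambda Q\,dy_1 .
\]
It satisfies $|\partial^\alpha P|\lesssim e^{-|y_2|/3}$ and $|\partial^\alpha\partial_1P|\lesssim e^{-|y|/3}$ on $\RR^2$, and $|\partial^\alpha P|\lesssim e^{-|y|/3}$ for $y_1>0$.
\item[(iii)] {\rm(\cite[Appendix D]{BGMY})} The constant
\begin{equation}\label{defc}
c=2\int_\RR\frac{|\hat F(\xi)|^2}{1+\xi^2}\,d\xi\Big/\int_\RR|\hat F(\xi)|^2d\xi
\end{equation}
satisfies $1<c<2$.
\end{enumerate}
\end{lemma}

The upper bound in (iii) is obvious. The lower bound is proved analytically in the cited reference.

Since $L(1+R)=1$ and $\int\Lambda Q=-\int Q$, we have
\begin{equation}\label{kappas}
\kappa_0:=(1+R,Q)=\frac12\int Q,\qquad\kappa_1:=(P,Q)>0,\qquad L\partial_1R=(1+R)\partial_1V .
\end{equation}
The limit $P_-(y_2)$ of $P$ as $y_1\to-\infty$ solves $P_--P_-''=-F$. Multiplying $\partial_1LP=\Lambda Q$ by $P$ and integrating by parts gives
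\begin{equation}\label{flux}
(P,\Lambda Q)+\frac12(\partial_1V,P^2)=-\frac12\int_\RR\big(P_-^2+(P_-')^2\big)=-c\kappa_1 .
\end{equation}

Set $(\Phi_0,\Phi_1,\Phi_2,\Phi_3)=(\Lambda Q,\partial_1Q,\partial_2Q,P)$. The span $\mathcal N\subset H^1_a$ of these functions is invariant under $\cA=\partial_1L$, which is nilpotent on it. The $\Phi_j$ and $R$ are linearly independent. Hence we can fix $Z_0,\dots,Z_3\in C_c^\infty(\RR^2)$ with
\begin{equation}\label{dual}
(\Phi_i,Z_j)=\delta_{ij},\qquad(R,Z_j)=0,
\end{equation}
where $Z_2$ is odd in $y_2$ and the others are even in $y_2$. From (i) and the usual compactness argument, for all $f\in H^1$,
\begin{equation}\label{coer}
\|f\|_{H^1}^2\le C(Lf,f)+C'\Big((f,Q)^2+\sum_{j\le2}(f,Z_j)^2\Big).
\end{equation}

Let $\cA_0=\partial_1(1-\Delta)$. After conjugation by $e^{ay_1}$, it is a Fourier multiplier whose symbol has real part
\begin{equation}\label{symbol}
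-a(1+|k|^2-a^2)-2ak_1^2\le-\tfrac a2(1+|k|^2).
\end{equation}
Therefore $(z-\cA_0)^{-1}:H^{n-1}_a\to H^{n+1}_a$ is uniformly bounded and continuous in $z$ for $\RE z\geq0$. It tends strongly to $0$ as $|z|\to\infty$.

\subsection{Absence of eigenvalues}

\begin{lemma}\label{noeig}
Let $\RE z\geq0$ and $z\neq0$. If $\phi\in H^1_a$ is complex-valued and $\cA\phi=z\phi$, then $\phi=0$.
\end{lemma}
\begin{proof}
Set $G=V\phi$, so that $\phi=-(z-\cA_0)^{-1}\partial_1G$. By iteration, $\phi\in H^n_a$ for all $n$. Hence $G$ is a Schwartz function.

\emph{Step 1. The case $\RE z>0$.} The resolvent is the Laplace transform of $e^{s\cA_0}$, both in $L^2_a$ and in $L^2$. Thus $\phi\in H^n$ for all $n$. Pairing the equation with $Q$ gives $(\phi,Q)=0$. Pairing it with $L\bar\phi$ and taking real parts gives $(L\phi,\bar\phi)=0$. By Lemma \ref{known}(i), $\phi\in\mathcal N$, and so $\phi=0$.

\emph{Step 2. Vanishing on the real characteristic curve.} From now on $z=i\omega$ with $\omega\in\RR\setminus\{0\}$. Let $\mathsf p(k)=k_1(1+|k|^2)$. Then $\phi$ is the limit in $L^2_a$, as $\epsilon\downarrow0$, of the functions $\phi_\epsilon$ defined by
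\[
\hat\phi_\epsilon=\frac{-ik_1\hat G}{\epsilon+i(\omega-\mathsf p)} .
\]
Since $(\phi,\bar G)=\int V|\phi|^2$ is real,
\[
0=\lim_{\epsilon\downarrow0}\int\frac{\epsilon k_1|\hat G|^2}{\epsilon^2+(\omega-\mathsf p)^2}\,dk=\pi\int_{\{\mathsf p=\omega\}}\frac{k_1|\hat G|^2}{|\nabla\mathsf p|} .
\]
On this curve $k_1$ has the sign of $\omega$, so $\hat G$ vanishes there. As $\partial_{k_1}\mathsf p\geq1$, it follows that
\begin{equation}\label{div}
\hat\phi=\frac{k_1\hat G}{\mathsf p-\omega}\in L^2 .
\end{equation}

\emph{Step 3. Vanishing on the complex branches.} Put $v_1=y_1+\sqrt3y_2$ and $v_2=y_1-\sqrt3y_2$, and let $(\xi,w)$ be the dual variables. Then $k=(\xi+w,\sqrt3(\xi-w))$ and
\[
\mathsf p=q(\xi)+q(w),\qquad q(w)=4w^3+w .
\]
Suppose that
\begin{equation}\label{tau}
e^{\tau|v_2|}\phi\in L^2\quad\text{for some }\tau\geq0,
\end{equation}
which is true for $\tau=0$. Since $V\lesssim e^{-2|y|}$ and $|v_j|\le2|y|$, the function $\hat G(\xi,w)$ is holomorphic in the domain $|\IM\xi|+(|\IM w|-\tau)^+<1$.

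For real $\xi$, the equation $q(w)=\omega-q(\xi)$ has three simple roots. The real root $w_0(\xi)$ is decreasing and real analytic. The other two are
\[
w_\pm(\xi)=-\tfrac12w_0\pm\tfrac i2\sqrt{1+3w_0^2}.
\]
We claim that, for real $\xi$ and $j\in\{0,+,-\}$,
\begin{equation}\label{vanish}
\hat G(\xi,w_j(\xi))=0\quad\text{whenever }|\IM w_j(\xi)|<\tau+1 .
\end{equation}
For $j=0$ this is Step 2.

To treat $j=\pm$, let $\xi^*$ be the real solution of $q(\xi^*)=\omega$. As $w$ runs over $i[-\frac12,\frac12]$, the number $\omega-q(w)$ stays in the segment $\omega+i[-3^{-3/2},3^{-3/2}]$. This segment avoids the critical values $\pm i3^{-3/2}$ of $q$, because $\omega\ne0$. So the branch of $q^{-1}$ through $\xi^*$ is holomorphic near it.

Along the segment, this branch satisfies $|\IM q^{-1}|<12^{-1/2}$. Indeed, if $\xi=\xi'\pm i12^{-1/2}$ with $\xi'$ real, then $|\IM q(\xi)|=3^{-3/2}+\sqrt{12}\,\xi'^2$, and $\RE q(\xi)=0$ when $\xi'=0$. Thus $q(\xi)$ is not on the segment.

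Since $12^{-1/2}+\frac12<1$, the function $w\mapsto\hat G(q^{-1}(\omega-q(w)),w)$ is holomorphic near $i[-\frac12,\frac12]$. It vanishes for small real $w$, hence also near $w=\pm\frac i2=w_\pm(\xi^*)$. This proves \eqref{vanish} for $\xi$ near $\xi^*$. The set $\{\xi:|\IM w_\pm(\xi)|<\tau+1\}$ is an interval containing $\xi^*$, so \eqref{vanish} follows by analyticity in $\xi$.

\emph{Step 4. Conclusion.} Let a tilde denote the Fourier transform in $v_1$. Expanding \eqref{div} in partial fractions with respect to $w$, we get
\[
\tilde\phi=\sum_ja_j(\xi)\phi_j,\qquad a_j=\frac{\xi+w_j}{q'(w_j)},
\]
where $\phi_j(\xi,\cdot)$ is the $L^2$ solution of $(-i\partial_{v_2}-w_j)\phi_j=\tilde G$. The $a_j$ are continuous and tend to $0$ as $|\xi|\to\infty$. Consider the two formulas
\[
\phi_j=i\int_{-\infty}^{v_2}e^{iw_j(v_2-v)}\tilde G(\xi,v)\,dv,\qquad\phi_j=-i\int_{v_2}^\infty e^{iw_j(v_2-v)}\tilde G(\xi,v)\,dv .
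\]
The first holds if $\IM w_j>0$ and the second if $\IM w_j<0$. By \eqref{vanish}, both hold if $|\IM w_j|<\tau+1$.

Let $|\tau'|<\tau+1$. We may use the first formula when $\IM w_j\geq\tau'$, and the second otherwise. In both cases, the kernel conjugated by $e^{\tau'v_2}$ is bounded by $e^{-|\tau'-\IM w_j||v_2-v|}$. By the Plancherel identity in $\xi$,
\begin{equation}\label{carleman}
\|\langle v_2\rangle^{-1}e^{\tau'v_2}\phi\|\le\epsilon(\tau')\|\langle v_2\rangle e^{\tau'v_2}V\phi\|,\qquad\epsilon(\tau')=C\sup_{\xi\in\RR}\sum_j\frac{|a_j(\xi)|}{1+|\tau'-\IM w_j(\xi)|}.
\end{equation}
The right-hand side is finite because $V\lesssim e^{-|v_2|}$. Hence \eqref{tau} holds with $\tau+\frac12$, and by induction for every $\tau$. Thus \eqref{carleman} holds for every $\tau'$. Since $\epsilon(\tau')\to0$ as $\tau'\to\infty$ and $\langle v_2\rangle^2V$ is bounded, we conclude that $\phi=0$.
\end{proof}

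\subsection{Local decay}

\begin{proposition}\label{lin}
Let $\phi\in C([0,S];L^2_a)\cap L^2(0,S;H^1_a)$ satisfy
\[
\phi_s-\cA\phi=\sum_{j=0}^3m_j(s)\Phi_j+H,\qquad(\phi,Z_j)=0\quad(0\le j\le3).
\]
Then, with a constant independent of $S$,
\[
\int_0^S\big(\|\phi\|^2_{H^1_a}+|\vec m|^2\big)ds\lesssim\|\phi(0)\|^2_{L^2_a}+\int_0^S\|H\|^2_{H^{-1}_a}ds .
\]
\end{proposition}
\begin{proof}
Pairing with $Z_j$ gives $|\vec m|\lesssim\|\phi\|_{L^2_a}+\|H\|_{H^{-1}_a}$. It also gives $\phi_s=\Pi\cA\phi+\Pi H$, where $\Pi f=f-\sum(f,Z_j)\Phi_j$. Write $\Pi\cA=\cA_0+\mathcal K$. The operator $\mathcal K$ is bounded from $L^2_a$ to $H^{-1}_a$, and compact from $H^1_a$ to $H^{-1}_a$.

By \eqref{symbol} and a contraction argument, $\Pi\cA$ generates a strongly continuous semigroup on $\Pi L^2_a$. The same argument shows that, on time intervals of length one, the norm of a solution in $L^\infty L^2_a\cap L^2H^1_a$ is bounded by the norms of the data in $L^2_a$ and of the source in $L^2H^{-1}_a$. Summing over such intervals with Young's inequality, we only need to show that the semigroup decays exponentially. By the Gearhart--Pr\"uss theorem \cite{Pr}, it suffices to prove
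\[
\|f\|_{H^1_a}\lesssim\|(z-\Pi\cA)f\|_{H^{-1}_a}\quad\text{for }f\in\Pi H^1_a,\ \RE z\geq0 .
\]
Indeed, this bound and connectedness place the closed half-plane in the resolvent set.

If the bound fails, there exist $z_n$ and $f_n$ with $\|f_n\|_{H^1_a}=1$ and $f_n=(z_n-\cA_0)^{-1}(\mathcal Kf_n+o(1))$. Along a subsequence, $\mathcal Kf_n$ converges in $H^{-1}_a$. Therefore $z_n$ is bounded. In the limit we find $f\in\Pi H^1_a\setminus\{0\}$ and $\RE z\geq0$ with $(z-\cA)f\in\mathcal N$. We show that $f\in\mathcal N$, which contradicts $\Pi f=f\ne0$.

If $z\ne0$, then $z-\cA$ is invertible on $\mathcal N$, and $f\in\mathcal N$ by Lemma \ref{noeig}.

If $z=0$, write $\cA f=\sum c_j\Phi_j$. Pairing with $Q$ gives $c_3=0$. Pairing with $\int_{-\infty}^{y_1}\partial_2Q$, which is odd in $y_2$, gives $c_2\int(\int\partial_2Q\,dy_1)^2dy_2=0$. Hence $g=f-c_0P+\frac12c_1\Lambda Q$ satisfies $\partial_1Lg=0$, and so $Lg=0$ in $H_a^{-1}$. Then $g=(1-\Delta)^{-1}(Vg)\in H^1$, so $g\in\ker L$ and $f\in\mathcal N$.
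\end{proof}

\section{Modulation close to the soliton}\label{S3}

\subsection{Decomposition of the solution}
In Sections \ref{S3}--\ref{S6}, $\delta>0$ is small and $u$ solves \eqref{ZK} with
\begin{equation}\label{data}
u(0)=Q_{\lambda_0,0}+\Theta_0,\qquad0<\lambda_0\le1,\qquad\|\Theta_0\|_{H^1}+\|\Theta_0(\lambda_0\,\cdot)\|_{H^1_\sol}\le\delta .
\end{equation}
Let $\Theta$ be the solution of \eqref{ZK} with $\Theta(0)=\Theta_0$. By the conservation laws, it is global and $\|\Theta(t)\|_{H^1}\lesssim\delta$.

Given $\lambda(t)>0$ and $X(t)=(\sigma(t),X_2(t))$, we define $s=\int_0^t\lambda^{-3}$ and
\[
\eps(s,y)=\lambda u(t,\lambda y+X)-Q(y),\qquad\theta(s,y)=\lambda\Theta(t,\lambda y+X),\qquad\eta=\eps-\theta .
\]
We also set $p=X_s/\lambda-(1,0)$. Then
\begin{align}
\eps_s-\cA\eps&=\ls\Lambda(Q+\eps)+p\cdot\nabla(Q+\eps)-\partial_1(3Q\eps^2+\eps^3),\label{eqeps}\\
\theta_s-\cA_0\theta&=\ls\Lambda\theta+p\cdot\nabla\theta-\partial_1(\theta^3).\label{eqtheta}
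\end{align}

\begin{lemma}\label{decomp}
There exist $C^1$ functions $\lambda$ and $X$, with $\lambda(0)=\lambda_0$ and $X(0)=0$, such that $(\eta,Z_j)=0$ for $j=0,1,2$. They are defined on the maximal interval $I=[0,T_1)$ on which $u$ exists and $\lambda<2\lambda_0$. With $\beta=(\eta,Z_3)$, we have on $I$
\begin{equation}\label{small}
\|\eps\|_{H^1}+\|\eta\|_{H^1}+\Big|\ls\Big|+|p|+|\beta|+|\beta_s|\lesssim\delta^{\frac12}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{dual} and the implicit function theorem applied to $u-\Theta$, the parameters exist as long as $\|\eta\|_{H^1}$ stays below a small fixed constant. By \eqref{data} and $\lambda<2\lambda_0$, we have $|M(u)-M(Q)|+\lambda^2|E(u)|\lesssim\delta$. Expanding the mass and the energy,
\[
2(\eps,Q)+\|\eps\|^2=O(\delta),\qquad(L\eps,\eps)=O(\delta+\|\eps\|_{H^1}^3).
\]
Moreover, $\|\theta\|_{H^1}\lesssim\delta$, so $(\eps,Z_j)=O(\delta)$ for $j\le2$. Thus \eqref{coer} gives $\|\eps\|^2_{H^1}\lesssim\delta$, and the decomposition extends to $I$. The other bounds follow by pairing the difference of \eqref{eqeps} and \eqref{eqtheta} with the $Z_j$.
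\end{proof}

In particular, $\sigma$ is increasing and can serve as a time variable, with
\begin{equation}\label{times}
d\sigma=(1+p_1)\lambda\,ds\approx\lambda\,ds=\lambda^{-2}dt .
\end{equation}

Fix $Z\in C_c^\infty(\RR^2)$ with $\int Z=1$, and set
\[
\vartheta=(\theta,Z),\qquad\gamma=\|\nabla\theta\|_{L^2_\sol},\qquad Y=\vartheta R+\beta P,\qquad\zeta=\eta-Y .
\]
By \eqref{dual}, $\zeta$ is orthogonal to the four functions $Z_j$. Moreover, $\zeta(0)=-\vartheta(0)R$ and $|\vartheta(0)|\lesssim\delta\lambda_0$. Scaling, the Gagliardo--Nirenberg inequality, the Poincar\'e inequality for the measure $e^{-|y|/6}dy$, and \eqref{eqtheta} give
\begin{equation}\label{theta}
\begin{gathered}
\|\theta\|\lesssim\delta,\qquad\gamma\le\|\nabla\theta\|\lesssim\delta\lambda,\qquad\vartheta^2\lesssim\|\theta\|_{L^4}^2\lesssim\delta^2\lambda,\\
\|\theta-\vartheta\|_{H^1_\sol}+\Big|\vartheta_s-\ls\vartheta\Big|\lesssim\gamma .
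\end{gathered}
\end{equation}

The difference of \eqref{eqeps} and \eqref{eqtheta} reads
\begin{equation}\label{eqzeta}
\zeta_s-\cA\zeta-\ls\Lambda\zeta-p\cdot\nabla\zeta=\sum_jm_j\Phi_j+G_0-\partial_1G_1-\partial_1\big((\theta+\zeta)^3-\theta^3\big),
\end{equation}
where $\vec m=(\ls+\beta,\,p_1,\,p_2,\,-\beta_s)$ and
\[
G_0=\ls\Lambda Y+p\cdot\nabla Y-\vartheta_sR,\qquad G_1=V(\theta-\vartheta)+3Q\eps^2+\eps^3-(\eps-Y)^3 .
\]

\subsection{The reduced system}
Define
\begin{gather*}
\tilde\eps=\eps-\vartheta(1+R)=\beta P+\zeta+(\theta-\vartheta),\qquad\rho=\|\zeta\|_{H^1_\sol}+|\vec m|+\gamma+\vartheta^2+\beta^2,\\
b=(\eps,Q)+\vartheta(\tilde\eps,R)+\tfrac12\vartheta^2(1+R,R),\qquad\cE=\frac b{\lambda^2},\qquad J(t)=\int_0^t\frac{\dot\lambda^2}\lambda\,dt' .
\end{gather*}
By \eqref{kappas} and \eqref{theta},
\begin{equation}\label{bexp}
|b-\kappa_0\vartheta-\kappa_1\beta|\lesssim\|\zeta\|_{L^2_\sol}+\gamma+\vartheta^2+\beta^2\le\rho .
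\end{equation}

\begin{proposition}\label{main}
For $\delta$ small, the following hold on $I$:
\begin{gather}
|\beta|\lesssim\delta\lambda^{\frac12},\qquad|b|+\|\zeta\|_{L^2_\sol}\lesssim\delta\lambda,\label{R1}\\
\int_I\frac{\rho^2}{\lambda^2}\,ds\lesssim\delta^2,\qquad\int_I\frac{\vartheta^2+\beta^2}\lambda\,ds+\int_I(\dot\lambda^2+\cE^2)\,dt\lesssim\delta,\label{R2}\\
\big|\lambda^2\cE_s-(2-c)\kappa_1\beta^2\big|\lesssim|\beta|\rho+\rho^2,\label{R3}\\
C^{-1}J(t)-C\delta^2\le\cE(t)-\cE(0)\le CJ(t)+C\delta^2 .\label{R4}
\end{gather}
\end{proposition}

\section{The bootstrap setting}\label{S4}

\subsection{Bootstrap estimates}
On compact subintervals of $I$, all quantities in Proposition \ref{main} depend continuously on $\Theta_0\in H^1$. We may therefore assume that $\Theta_0\in H^n$ for all $n$.

The function $u-\Theta-Q_{\lambda,X}$ then vanishes at $t=0$. It solves a linear equation of ZK type with smooth bounded coefficients and an exponentially localized source. As in \cite{Ka}, a weighted estimate with truncated weights shows that it decays exponentially as $x_1\to+\infty$, together with its derivatives. This justifies the computations of Section \ref{S5}.

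We work on the maximal interval $[0,t^*)\subset I$ on which
\begin{equation}\label{BS}
\beta^2\le\delta^{\frac32}\lambda,\qquad\int_0^s\Big(\beta^2+\Big(\ls\Big)^2\Big)\frac{ds'}\lambda\le\delta^{\frac12}.
\end{equation}
Time integrals are taken over this interval until \eqref{BS} is improved in Section \ref{S6}.

Let $h=\frac d{d\sigma}\log\lambda$, with $\lambda$ extended by $\lambda_0$ for $\sigma<0$. Then $\int h^2d\sigma\lesssim\delta^{1/2}$. We have no pointwise bound on $h$, so we define an averaged scale $\ell$ by
\[
\log\ell(\sigma)=\int_{\sigma-1}^\sigma\log\lambda\,d\sigma',\qquad\bar h=\frac d{d\sigma}\log\ell=\int_{\sigma-1}^\sigma h\,d\sigma' .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{ell}
|\bar h|+\Big|\log\frac\lambda\ell\Big|\lesssim\delta^{\frac14},\qquad\int\bar h^4d\sigma\lesssim\delta,\qquad\Big|\frac{\ell_s}\ell\Big|\approx\lambda|\bar h| .
\end{equation}

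\subsection{Trace estimate for the background}

\begin{lemma}\label{back}
We have $\displaystyle\int\Big(\frac{\gamma^2}{\lambda^2}+\frac{\vartheta^2}\lambda\Big)ds\lesssim\delta^2$.
\end{lemma}
\begin{proof}
Let $\psi(z)=(1+e^{-az})^{-1}$ and $\Psi=\psi(z)$, where $z=(x_1-\sigma)/\ell$. Primes on $\Psi$ denote $x_1$-derivatives. Set $e_\Theta=|\nabla\Theta|^2+\Theta^2-\frac12\Theta^4$. Integration by parts gives
\begin{align*}
\frac d{dt}\int e_\Theta\Psi={}&-\int\Big[(\Delta\Theta+\Theta^3)^2+2|\nabla\partial_1\Theta|^2+3(\partial_1\Theta)^2+(\partial_2\Theta)^2\Big]\Psi'\\
&+\int\Big[6\Theta^2(\partial_1\Theta)^2+\tfrac32\Theta^4\Big]\Psi'+\int\big[(\partial_1\Theta)^2+\Theta^2\big]\Psi'''-\dot\sigma\int e_\Theta(1+z\ell\bar h)\Psi' .
\end{align*}
Here $\dot\sigma\approx\lambda^{-2}\gtrsim1$, and $|\Psi'''|\le a^2\ell^{-2}\Psi'\le\frac1{10}\dot\sigma\Psi'$. The one-dimensional Sobolev inequality gives
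\[
\int\Theta^4\Psi'\le\sup_{x_1}\|\Theta(x_1,\cdot)\|^2_{L^2}\int\|\Theta(x_1,\cdot)\|^2_{L^\infty}\Psi'dx_1\lesssim\delta^2\int\big(\Theta^2+(\partial_2\Theta)^2\big)\Psi' .
\]
The embedding $H^1\subset L^4$ gives
\[
\int\Theta^2(\partial_1\Theta)^2\Psi'\lesssim\delta^2\big\|\sqrt{\Psi'}\,\partial_1\Theta\big\|^2_{H^1}\lesssim\delta^2\int\big(|\nabla\partial_1\Theta|^2+\dot\sigma(\partial_1\Theta)^2\big)\Psi' .
\]
Finally, $|z\ell\bar h|\le\frac14+C(z\ell\bar h)^4$ and $z^4\Psi'\lesssim\ell^{-1}$. Hence
\[
\frac d{dt}\int e_\Theta\Psi+\frac{\dot\sigma}4\int(|\nabla\Theta|^2+\Theta^2)\Psi'\lesssim\delta^2\dot\sigma\bar h^4 .
\]
We integrate in time, using $|\int e_\Theta\Psi|\lesssim\delta^2$ and \eqref{ell}. In the rescaled variables, the result is
\[
\iint\big(\lambda^{-2}|\nabla\theta|^2+\theta^2\big)e^{-2a|y_1|}\,dy\,ds\lesssim\delta^2 .
\]
This bounds the term in $\gamma$. For the other term, use
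\[
\vartheta^2\lesssim\int_{|y_1|\le C}\sup_{y_2}\theta^2\,dy_1\lesssim\lambda\int_{|y_1|\le C}\big(\theta^2+\lambda^{-2}(\partial_2\theta)^2\big)dy .\qedhere
\]
\end{proof}

Lemma \ref{back}, \eqref{theta} and \eqref{BS} show that
\begin{equation}\label{R0}
\cR_0:=\gamma+\vartheta^2+\beta^2+\delta\lambda(|\vartheta|+|\beta|)\quad\text{satisfies}\quad\int\frac{\cR_0^2}{\lambda^2}\,ds\lesssim\delta^2 .
\end{equation}

\section{Local energy estimates}\label{S5}

\begin{lemma}\label{energy}
We have $\|\zeta\|_{L^2_\sol}\lesssim\delta\lambda$ and $\int\rho^2\lambda^{-2}ds\lesssim\delta^2$.
\end{lemma}
\begin{proof}
We first choose a large constant $A$, and then take $\delta$ small depending on $A$. In this proof, constants are independent of $A$ unless they are written $C_A$ or $\lesssim_A$.

\emph{Step 1. The weight.} Set
\[
W(s,y_1)=e^{\lambda y_1/A}\varphi(z),\qquad z=\frac{\lambda y_1}\ell,\qquad\varphi(z)=\frac1{e^{-2az}+e^{-4aA}} .
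\]
Primes on $W$ denote $y_1$-derivatives. We have $\varphi'/\varphi=2a/(1+e^{2az-4aA})$, $|\varphi''|\le2a\varphi'$ and $|\varphi'''|\le4a^2\varphi'$. Together with \eqref{ell}, this gives
\begin{equation}\label{W}
\begin{gathered}
\frac\lambda AW\le W'\le W,\qquad|W''|+|W'''|\le\frac14W',\qquad W\approx W'\approx e^{2ay_1}\ \text{ for }|y_1|\le2A,\\
W\lesssim e^{3ay_1^+-ay_1^-},\qquad\frac W{W'}\lesssim e^{3ay_1^+},\qquad W'\gtrsim e^{-3a|y_1|}.
\end{gathered}
\end{equation}
Let
\[
\cD^2=\int(|\nabla\zeta|^2+\zeta^2)W',\qquad\|g\|_*=\Big\|\frac{W}{\sqrt{W'}}\,g\Big\|,\qquad\cR=\cR_0+\delta^{\frac12}(\cD+|\vec m|).
\]
Then $\|\zeta\|_{H^1_\sol}+\|\zeta\sqrt{W'}\|_{H^1}\lesssim\cD$ and $\lambda\|\zeta\sqrt W\|^2_{H^1}\lesssim A\cD^2$.

\emph{Step 2. The source terms.} The functions $\Phi_j$, $R$, $\nabla P$, $\nabla R$, $\Lambda P$ and $\Lambda R$ are bounded by a multiple of $\Upsilon=e^{-(|y_2|+y_1^+)/5}$. By \eqref{W}, $\Upsilon W/\sqrt{W'}$ is bounded in $L^2\cap L^\infty$, and $\Upsilon W/W'$ is bounded. Since $\zeta=\eta-Y$ with $\|\eta\|_{H^1}+\|Y\|_{L^\infty}\lesssim\delta^{1/2}$, we also have
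\begin{equation}\label{mult}
\|\zeta g\|_{L^q}+\|\theta g\|_{L^q}\lesssim\delta^{\frac12}\|g\|_{H^1}\qquad(q=2,4).
\end{equation}

We claim that
\begin{equation}\label{source}
\|G_0\|_*+\|G_1\|_*\lesssim\cR .
\end{equation}
By \eqref{theta},
\[
\|G_0\|_*\lesssim(|\beta|+|\vec m|)(|\vartheta|+|\beta|)+\gamma,\qquad\|V(\theta-\vartheta)\|_*\lesssim\gamma .
\]
Since $|\eps|\le|\zeta|+|Y|+|\vartheta|+|\theta-\vartheta|$, estimate \eqref{mult} gives
\[
\|Q\eps^2\|_*\lesssim\delta^{\frac12}\cD+\vartheta^2+\beta^2+\gamma^2 .
\]
Last, $|\eps^3-(\eps-Y)^3|\lesssim|Y|(\zeta^2+Y^2+\theta^2)$. The $\|\cdot\|_*$ norm of this term is at most
\[
C(|\vartheta|+|\beta|)\big(\delta^{\frac12}\cD+\vartheta^2+\beta^2+\|\theta\|^2_{L^4}\big).
\]
As $\|\theta\|_{L^4}^2\lesssim\delta^2\lambda$, this proves \eqref{source}.

\emph{Step 3. The weighted mass.} By \eqref{eqzeta} and integration by parts,
\begin{align*}
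\frac d{ds}\int\zeta^2W={}&-\int\big(3(\partial_1\zeta)^2+(\partial_2\zeta)^2+(1+p_1)\zeta^2\big)W'+\int\zeta^2W'''+\int\zeta^2(VW'-W\partial_1V)\\
&-\frac{\ell_s}\ell\int z\varphi'(z)e^{\lambda y_1/A}\zeta^2+2\Big(\sum_jm_j\Phi_j+G_0-\partial_1G_1,\,\zeta W\Big)\\
&+\int\big(\tfrac32\zeta^2+4\theta\zeta+3\theta^2\big)\zeta^2W'-\int(2\zeta+6\theta)(\partial_1\theta)\zeta^2W .
\end{align*}
Let $\chi_A=\chi(\cdot/A)$, where $\chi$ is smooth, equal to $1$ on $\{|y|\le1\}$ and supported in $\{|y|\le2\}$. We estimate the terms in turn.

By \eqref{W}, the term containing $V$ is at most $C\|\chi_A\zeta\|^2_{L^2_a}+Ce^{-A}\cD^2$.

Consider the term containing $\ell_s$. For $z\geq0$ we have $z\varphi'\lesssim_A\varphi$, so this region contributes at most
\[
C_A\lambda|\bar h|\int\zeta^2W\lesssim_A\delta^{\frac14}\cD^2 .
\]
For $z\le0$, the coefficient of $\zeta^2$ is at most
\[
C\lambda|\bar h||y_1|W'\le\tfrac1{20}W'+C(\lambda\bar h)^4e^{-a|y_1|/2},
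\]
and $\int\zeta^2e^{-a|y_1|/2}\lesssim\delta$.

By \eqref{source}, the scalar product is at most $C(|\vec m|+\cR)\cD$.

By \eqref{mult} and $\|\nabla\theta\|\lesssim\delta\lambda$, the last line is at most
\[
C\delta\cD^2+C\delta\lambda\|\zeta\sqrt W\|_{H^1}^2\lesssim A\delta\cD^2 .
\]

We now divide by $\ell^2$. Differentiating this factor costs $2|\ell_s/\ell|\int\zeta^2W\lesssim A\delta^{1/4}\cD^2$. We integrate in time, using \eqref{ell}, \eqref{R0} and $|\vartheta(0)|\lesssim\delta\lambda_0$. This gives
\begin{equation}\label{kato}
\frac1{\ell^2}\int\zeta^2W+\frac14\int_0^s\frac{\cD^2}{\ell^2}\le C\int_0^s\frac{\|\chi_A\zeta\|^2_{L^2_a}+|\vec m|^2}{\ell^2}+C\delta^2 .
\end{equation}

\emph{Step 4. The soliton region.} For $A$ large, $\phi=\ell^{-1}\chi_A\zeta$ is orthogonal to the $Z_j$. It solves
\[
\phi_s-\cA\phi=\ell^{-1}\Big(\sum_jm_j\Phi_j+H\Big),
\]
where
\begin{align*}
H={}&[\chi_A,\cA]\zeta+(\chi_A-1)\sum_jm_j\Phi_j\\
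&+\chi_A\Big(\ls\Lambda\zeta+p\cdot\nabla\zeta-\frac{\ell_s}\ell\zeta+G_0-\partial_1G_1-\partial_1\big((\theta+\zeta)^3-\theta^3\big)\Big).
\end{align*}
The commutator is an operator of order two. Its coefficients are $O(1/A)$ and supported in $\{|y|\le2A\}$, where $W'\approx e^{2ay_1}$. Moreover, $\|(1-\chi_A)\Phi_j\|_{L^2_a}\lesssim1/A$. The second line is controlled by \eqref{small}, \eqref{ell} and \eqref{source}. Thus
\[
\|H\|_{H^{-1}_a}\le\frac CA(\cD+|\vec m|)+C_A\big(\cR+\delta^{\frac14}\cD\big).
\]
Proposition \ref{lin} and \eqref{R0} give
\[
\int_0^s\frac{\|\chi_A\zeta\|^2_{L^2_a}+|\vec m|^2}{\ell^2}\le\Big(\frac C{A^2}+C_A\delta^{\frac12}\Big)\int_0^s\frac{\cD^2+|\vec m|^2}{\ell^2}+C_A\delta^2 .
\]
We combine this with \eqref{kato}, fix $A$ large and take $\delta$ small. We obtain
\[
\frac1{\ell^2}\int\zeta^2W+\int_0^s\frac{\cD^2+|\vec m|^2}{\ell^2}\lesssim\delta^2 .
\]
Together with \eqref{R0}, this proves the lemma.
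\end{proof}

\section{Closing the parameter estimates}\label{S6}

\subsection{The equation of $b$}
Terms of size $|\vartheta|\rho$ are not acceptable in \eqref{R3}. The correction terms in the definition of $b$ are there to remove them.

Call a term \emph{negligible} if it is $O(|\beta|\rho+\rho^2)$. We have
\begin{equation}\label{close}
\|\tilde\eps-\beta P\|_{H^1_\sol}+\Big|\ls+\beta\Big|+|p|\lesssim\rho,\qquad\vartheta^2+\beta^2\le\rho\lesssim1 .
\end{equation}
Hence a product of at least three factors among $\vartheta$, $\|\tilde\eps\|_{H^1_\sol}$, $\ls$ and $p$ is negligible, unless it is a pure power of $\vartheta$.

We substitute $\eps=\vartheta(1+R)+\tilde\eps$ in \eqref{eqeps} and pair with $Q$ and with $R$. The pure powers of $\vartheta$ vanish, because their coefficients are integrals of functions that are odd in $y_1$. Up to negligible terms, we find
\begin{align*}
(\eps,Q)_s&=-\ls(\eps,\Lambda Q)-p\cdot(\eps,\nabla Q)+\tfrac12(\partial_1V,\eps^2)+(\partial_1Q,\eps^3)\\
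&=-\ls\vartheta(1+R,\Lambda Q)+\vartheta\big((1+R)\partial_1V,\tilde\eps\big)-c\kappa_1\beta^2,\\
\vartheta(\eps,R)_s&=\vartheta(\cA\tilde\eps,R)+\ls\vartheta(\Lambda Q,R).
\end{align*}
Here we used \eqref{flux}, \eqref{close} and $\cA(1+R)=0$. By \eqref{kappas}, $(\cA\tilde\eps,R)=-((1+R)\partial_1V,\tilde\eps)$, so the two terms linear in $\tilde\eps$ cancel in the sum.

By the definition of $b$,
\[
b_s=(\eps,Q)_s+\vartheta(\eps,R)_s+\vartheta_s(\tilde\eps,R),
\]
and the last term is negligible by \eqref{theta}. Since $\int\Lambda Q=-2\kappa_0$, we obtain
\[
b_s=2\kappa_0\ls\vartheta-c\kappa_1\beta^2+O(|\beta|\rho+\rho^2).
\]
By \eqref{bexp} and \eqref{close}, $2\ls(\kappa_0\vartheta-b)=2\kappa_1\beta^2+O(|\beta|\rho+\rho^2)$. Since $\lambda^2\cE_s=b_s-2\ls b$, this proves \eqref{R3}.

\subsection{End of the proof of Proposition \ref{main}}
We have $J=\int_0^s(\ls)^2\lambda^{-2}ds'$ and $c<2$. Thus \eqref{R3} and Lemma \ref{energy} imply \eqref{R4}. Since $|\cE(0)|\lesssim\delta/\lambda_0$ and $\lambda<2\lambda_0$, it follows that
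\[
\frac b\lambda=\lambda\cE\geq-C\delta .
\]
On the other hand, \eqref{R3} and \eqref{bexp} give
\[
\Big(\frac b\lambda\Big)_s=\frac1\lambda\Big(\lambda^2\cE_s+\ls b\Big)=\frac1\lambda\Big(-(c-1)\kappa_1\beta^2+O\big((|\vartheta|+\rho)(|\beta|+\rho)\big)\Big).
\]
We integrate, using $c>1$ and Lemmas \ref{back} and \ref{energy}, and obtain
\[
\frac b\lambda+\frac{(c-1)\kappa_1}2\int_0^s\frac{\beta^2}\lambda\lesssim\delta .
\]
Hence $|b|\lesssim\delta\lambda$ and $\int\beta^2\lambda^{-1}ds\lesssim\delta$. By \eqref{bexp}, \eqref{theta} and Lemma \ref{energy}, we then have $|\beta|\lesssim\delta\lambda^{1/2}$. Finally,
\[
\int(\dot\lambda^2+\cE^2)\,dt=\int\Big(\Big(\ls\Big)^2+b^2\Big)\frac{ds}\lambda\lesssim\int\frac{\vartheta^2+\beta^2+\rho^2}\lambda\,ds\lesssim\delta .
\]
These bounds strictly improve \eqref{BS}. Therefore $t^*=T_1$, and Proposition \ref{main} is proved. \qed

\medskip
We record a consequence. Expanding the energy, and using $\int\eps^4\lesssim\delta\|\nabla\eps\|^2$ and \eqref{R1}, we get
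\begin{equation}\label{grad}
\|\nabla\eps\|^2\lesssim\lambda^2|E(u)|+|(\eps,Q)|+\int Q^2\eps^2\lesssim\lambda^2(1+|E(u)|)+|b|+\vartheta^2+\beta^2 .
\end{equation}
The right-hand side is $O(\lambda)$. Thus $\lambda\|\nabla u\|\to\|\nabla Q\|$ whenever $\lambda\to0$.

\section{Proof of the main results}\label{S7}

\subsection{Proof of Theorem \ref{th1}}
Fix $\delta$ as in Proposition \ref{main}. The variational characterization of $Q$ (see \cite{We83,Me}) provides $\alpha_0>0$ with the following property. If $v\in H^1$ satisfies $\|v\|\le\|Q\|+\alpha_0$, $\|\nabla v\|=\|\nabla Q\|$ and $E(v)\le\alpha_0$, then a translate of $v$ or of $-v$ lies within $\delta/4$ of $Q$ in $H^1$.

Choose $t_0$ close to $T$ such that $\|\nabla u(t)\|\geq\|\nabla u(t_0)\|$ on $[t_0,T)$. Using the symmetries, which preserve \eqref{adm}, we may assume that $t_0=0$, that $\|\nabla u(0)\|=\|\nabla Q\|$, and that \eqref{data} holds with $\lambda_0=1$. By \eqref{small}, $\lambda\|\nabla u\|=\|\nabla Q\|+O(\delta^{1/2})$. Hence $\lambda\le\frac32$, $I=[0,T)$, and $\lambda\to0$ as $t\uparrow T$.

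By \eqref{R2}, $\dot\lambda$ and $\cE$ belong to $L^2(0,T)$. By \eqref{R4}, so does $J$. Thus $\lambda$ is admissible. The limit in (i) follows from \eqref{grad}. The Cauchy--Schwarz inequality gives $\lambda(t)=o(\sqrt{T-t})$, and Hardy's inequality gives $\lambda/(T-t)\in L^2$. This proves \eqref{lower}. Since $\dot\sigma\approx\lambda^{-2}$, we also obtain (ii).

We turn to (iii). We have $\|\nabla r\|=\lambda^{-1}\|\nabla\eps\|$. By \eqref{grad}, \eqref{R1} and \eqref{R2},
\[
\int_0^T\|\nabla r\|^4dt\lesssim T(1+|E(u)|)^2+\int_0^T\cE^2dt+\int\frac{\vartheta^4+\beta^4}\lambda\,ds<\infty .
\]
The function $r$ solves
\[
r_t+\partial_1(\Delta r+r^3)=\lambda^{-4}S\Big(s,\frac{x-X}\lambda\Big),\qquad S=\ls\Lambda Q+p\cdot\nabla Q-\partial_1(V\eps+3Q\eps^2).
\]
For any smooth function $\chi(x)$ with $\|\chi\|_{W^{3,\infty}}\le1$, it follows that
\[
\Big|\frac d{dt}\int r^2\chi\Big|\lesssim1+\|\nabla r\|^2+\lambda^{-3}(\vartheta^2+\beta^2+\rho^2).
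\]
The right-hand side belongs to $L^1(0,T)$ and does not depend on $\chi$. Hence $\sup_{t<T}\int_{|x|>n}r^2\to0$ as $n\to\infty$.

Now fix $\chi\in C_c^\infty$, and let $\Pi_n$ be the projection on frequencies $|k|\geq n$. For $t$ close to $T$, by (ii), the source term is $O(e^{-1/\lambda})$ in $H^{-1}$ on the support of $\chi$. Using $\|r\|_{L^6}^3\lesssim\|\nabla r\|^2$, we get, uniformly in $n$,
\[
\Big|\frac d{dt}\|\Pi_n(\chi r)\|^2\Big|+\|\partial_t(\chi r)\|_{H^{-2}}\lesssim_\chi1+\|\nabla r\|^3 .
\]
The right-hand side is again integrable. So $\chi r(t)$ converges in $H^{-2}$ and stays in a compact subset of $L^2$. Together with the tightness proved above, this shows that $r(t)$ converges in $L^2$. \qed

\subsection{Proof of Theorem \ref{th2}}
Constants may now depend on $N$. We choose successively a small $\kappa$, a small $\delta$, a large $K$ and a small $\epsilon$. Take $t_0$ close to $T$ with $\mu(t_0)=\max_{[t_0,T]}\mu$, and translate time so that $t_0=0$. Setting $\lambda_0=\mu(0)$ and $J_*(t)=\int_0^t\dot\mu^2/\mu$, we may assume that
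\begin{equation}\label{epsilon}
T+\lambda_0+\int_0^T(\dot\mu^2+J_*^2)\,dt\le\epsilon,\qquad\mu(t)\geq(T-t)^N\ \text{on }[0,T).
\end{equation}

\emph{Step 1. A family of solutions.} Let $k=3N+6$. Let $\chi\in C_c^\infty(\RR)$ be even and equal to $1$ near $0$. Define
\[
\cB=\{g\in H^k(\RR):\ g=0\text{ on }(-\infty,0],\ \|g\|_{H^k}\le\delta^2\}.
\]
For $g\in\cB$, let $\Theta$ be the solution of \eqref{ZK} with $\Theta(T,x)=g(x_1)\chi(x_2)$. The standard $H^k$ energy estimate gives $\|\Theta(t)\|_{H^k}\lesssim\delta^2$ on $[0,T]$. Thus $u(0)=Q_{\lambda_0,0}+\Theta(0)$ satisfies \eqref{data}, and $\|u\|\le\|Q\|+\delta$. The solution $u$ is even in $x_2$, so $X_2=0$.

Set $w=\log(\lambda/\mu(t))$. As long as $t<T$ and $|w|\le\frac12$, the solution exists, $\lambda<2\lambda_0$, and Proposition \ref{main} applies. We restrict ourselves to such times. We regard
\[
w,\qquad h=\frac d{d\sigma}\log\lambda,\qquad h_*=\frac d{d\sigma}\log\mu,\qquad B=\lambda\cE,\qquad f=\frac\vartheta\lambda
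\]
as functions of $\sigma$, extended by $0$ for $\sigma<0$. A prime denotes $d/d\sigma$, so $w'=h-h_*$.

Define $\|G\|_\sigma^2=\int_0^\sigma G^2\lambda^{-1}d\sigma'$. By \eqref{times}, $\|h\|_\sigma^2\approx J$ and $\|h_*\|^2_\sigma\approx J_*$. By \eqref{bexp}, \eqref{close} and \eqref{R2},
\begin{equation}\label{plant}
\kappa_1h=\kappa_0f-B+O(\rho/\lambda),\qquad\|\rho/\lambda\|_\sigma\lesssim1 .
\end{equation}
Since $\int h^2d\sigma\lesssim\delta$, the scale $\lambda$ varies by a bounded factor on intervals of length one. Hence convolution with a bounded kernel supported in $[0,1]$ is bounded for $\|\cdot\|_\sigma$.

\emph{Step 2. Two error terms.} We expand $\Theta$ in time at $t=T$, to order $N$. For $n\geq1$, $\partial_t^n\Theta(T,x_1,0)$ is a polynomial in $g,\dots,g^{(3n)}$, and each of its monomials contains a derivative of $g$. Define
\[
\Gamma(\sigma)=\sup_{0\le t\le T}\ \sup_{|x-(\sigma,0)|\le C}\big(|\nabla\Theta|+|\partial_t^N\Theta|\big)(t,x).
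\]
By the equation and local Sobolev inequalities, $\Gamma$ is bounded in $L^2\cap L^\infty(\RR)$. Now $f$ is an average of $\Theta(t)$ at scale $\lambda$ around $(\sigma,0)$, and $(T-t)^N\le\mu\lesssim\lambda$. Therefore
\begin{equation}\label{trace}
|f(\sigma)-g(\sigma)|\lesssim T\sum_{j=1}^{3N}|g^{(j)}(\sigma)|+\lambda\Gamma(\sigma),\qquad\|\lambda\Gamma\|_\sigma\lesssim1 .
\end{equation}
In particular, $|\vartheta(0)|\lesssim\lambda_0^2$. Since also $\gamma(0)\lesssim\lambda_0^2$ and $\beta(0)=0$, \eqref{bexp} gives $|\cE(0)|\lesssim1$.

Next, let $B^\sharp(\sigma)=\sup_{0\le\tau\le1}|B(\sigma)-B(\sigma-\tau)|$. By \eqref{R3}, for $\sigma>0$,
\[
|B'|\lesssim(|h|+\rho/\lambda)(|h|+\rho/\lambda+|B|).
\]
By \eqref{R2}, the second factor is $O(\delta^{1/2})$ in $L^2(d\sigma)$. The jump of $B$ at $0$ is $O(\lambda_0)$. The Cauchy--Schwarz inequality on $[\sigma-1,\sigma]$ then gives
\begin{equation}\label{Bsharp}
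\|B^\sharp\|_\sigma\lesssim\delta^{\frac12}\|h\|_\sigma+1 .
\end{equation}

\emph{Step 3. The feedback map.} Let
\[
\Omega(t)=4|w|+\frac{|\cE|+\|w\|_\sigma^2}{K(1+J_*)} .
\]
Let $t_g$ be the first time at which $\Omega=2$, or $t_g=T$ if there is none. Fix a continuous function $\chi_0:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. Set $\Xi(t)=\chi_0(\sup_{[0,t]}\Omega)$ for $t<t_g$, and $\Xi=0$ afterwards. Fix $\varsigma\in C_c^\infty(0,1)$ with $\int\varsigma=1$, and define
\[
\cT g=\kappa_0^{-1}\,\varsigma*\big[\Xi\,(B+\kappa_1h_*-\kappa\kappa_1w)\big],
\]
where the convolution is in $\sigma$.

We use the following elementary inequality. Let $U\geq0$ be nondecreasing. Since $\mu(t)\le\int_t^T|\dot\mu|$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int_{t_1}^T\mu\,dU\le\int_{t_1}^T|\dot\mu|\,U\,dt .
\end{equation}
Take for $U$ the function $\|w\|_\sigma^2$ stopped at $t_g$, so that $w^2d\sigma\approx\mu\,dU$. We also have $B^2d\sigma\approx\cE^2dt$ and $h_*^2d\sigma\approx\dot\mu^2dt$. Since $\Omega\le2$ before $t_g$, we get for every $t_1\in[0,T)$
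\begin{equation}\label{tail}
\int_{t\geq t_1}\Xi^2(B^2+h_*^2+w^2)\,d\sigma\lesssim K^2\int_{t_1}^T(1+J_*^2+\dot\mu^2)\,dt .
\end{equation}

For $t_1=0$, this gives $\|\cT g\|^2_{H^{k+1}}\lesssim K^2\epsilon$. Hence $\cT(\cB)\subset\cB$ for $\epsilon$ small. Moreover, $\sigma(t)\lesssim\int_0^{t_1}\mu^{-2}$ for $t\le\min(t_1,t_g)$. So \eqref{tail} shows that the tails of $\cT g$ are small uniformly in $g$. Thus $\cT(\cB)$ is relatively compact in $H^k$.

The map $\cT$ is continuous. Indeed, the contribution of the times $t\geq t_1$ is uniformly small by \eqref{tail}. The contribution of the times $t\le t_1$ is continuous in $g$, because the flow is continuous in $H^1$, because $h_*d\sigma=(\dot\mu/\mu)dt$, and because $\Xi$ vanishes before $\Omega$ reaches $2$. By the Schauder theorem, $\cT$ has a fixed point $g\in\cB$.

\emph{Step 4. The cutoff is never active.} For $K$ large, $\Omega(0)<1$. Consider the fixed point on the maximal interval starting at $0$ on which $\Omega\le1$. There $\Xi=1$, and the convolution involves only earlier times. By \eqref{plant},
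\[
w'+\kappa w=\kappa(w-\varsigma*w)+(\varsigma*h_*-h_*)+\frac{\varsigma*B-B}{\kappa_1}+\frac{\kappa_0}{\kappa_1}(f-g)+O(\rho/\lambda).
\]
We have $\|w-\varsigma*w\|_\sigma\lesssim\|w'\|_\sigma$ and $|\varsigma*B-B|\lesssim B^\sharp$. For $j\geq1$, since $\int\varsigma^{(j)}=0$,
\[
\|g^{(j)}\|_\sigma\lesssim\|B^\sharp\|_\sigma+\|h_*\|_\sigma+\|w\|_\sigma .
\]
On the other hand, by $w(0)=0$ and \eqref{ell}, for $\delta^{1/4}\ll\kappa$,
\[
\int_0^\sigma\frac{(w'+\kappa w)^2}\ell=\int_0^\sigma\frac{w'^2+(\kappa^2+\kappa\bar h)w^2}\ell+\frac{\kappa w^2(\sigma)}{\ell(\sigma)}\gtrsim\|w'\|_\sigma^2+\kappa^2\|w\|^2_\sigma .
\]
Combining these bounds with \eqref{trace}, \eqref{Bsharp} and $h=h_*+w'$, we obtain
\[
\|w'\|_\sigma+\kappa\|w\|_\sigma\lesssim(\kappa+\delta^{\frac12})\|w'\|_\sigma+T\|w\|_\sigma+\|h_*\|_\sigma+1 .
\]
For $\kappa$, $\delta$ and $\epsilon$ small, the first two terms on the right are absorbed. Using \eqref{R4} and $|\cE(0)|\lesssim1$, we find a constant $K_0$, independent of $K$ and $\epsilon$, such that
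\[
\|w'\|^2_\sigma+\|w\|_\sigma^2+|\cE|\le K_0(1+J_*).
\]
We take $K\geq4K_0$. By \eqref{fubini} and \eqref{epsilon},
\[
\sup w^2\le\int(w^2+w'^2)\,d\sigma\lesssim K_0\epsilon .
\]
Thus $\Omega\le\frac12$ for $\epsilon$ small, and by continuity $\Omega\le\frac12$ on the whole interval $[0,T)$.

Since $\mu=o(\sqrt{T-t})$, we have $\sigma\to\infty$ as $t\uparrow T$. As $w\in H^1(0,\infty)$, it follows that $w\to0$, that is, $\lambda(t)/\mu(t)\to1$. By \eqref{grad}, $\mu(t)\|\nabla u(t)\|\to\|\nabla Q\|$. Choosing $\delta\le\alpha$ completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{Bo} F. Bozgan, \emph{Infinite-point blow-up rates for the $L^2$-critical two-dimensional Zakharov--Kuznetsov equation}, arXiv:2612.06354.
\bibitem{BGMY} F. Bozgan, T.-E. Ghoul, N. Masmoudi and K. Yang, \emph{Blow-up dynamics for the $L^2$ critical case of the 2D Zakharov--Kuznetsov equation}, arXiv:2406.06568.
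\bibitem{CLY} G. Chen, Y. Lan and X. Yuan, \emph{On the near soliton dynamics for the 2D cubic Zakharov--Kuznetsov equations}, Comm. Math. Phys. (2025), arXiv:2407.00300.
\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov--Kuznetsov solitons}, Arch. Ration. Mech. Anal. 220 (2016).
\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, \emph{Blow-up in finite or infinite time of the 2D cubic Zakharov--Kuznetsov equation}, arXiv:1810.05121.
\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982).
\bibitem{GH} A. Gr\"unrock and S. Herr, \emph{The Fourier restriction norm method for the Zakharov--Kuznetsov equation}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{HR} J. Holmer and S. Roudenko, \emph{Spectral property for the 2D Zakharov--Kuznetsov equation}, arXiv:2605.27341.
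\bibitem{Ka} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg-de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem{KRS} C. Klein, S. Roudenko and N. Stoilov, \emph{Numerical study of Zakharov--Kuznetsov equations in two dimensions}, J. Nonlinear Sci. 31 (2021).
\bibitem{KV} P. Kuchment and B. Vainberg, \emph{On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials}, Comm. Partial Differential Equations 25 (2000).
\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\RR^n$}, Arch. Ration. Mech. Anal. 105 (1989).
\bibitem{LP} F. Linares and A. Pastor, \emph{Well-posedness for the two-dimensional modified Zakharov--Kuznetsov equation}, SIAM J. Math. Anal. 41 (2009).
\bibitem{Ma} N. Manatova, two preprints on infinite point blow-up for the critical gKdV equation, for $\frac12<\nu<1$ (2025) and $\nu=\frac12$ (2026); see the account in \cite[Sections 1.2 and 1.9]{Bo}.
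\bibitem{MMR1} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical generalized Korteweg-de Vries equation I: dynamics near the soliton}, Acta Math. 212 (2014).
\bibitem{MMR3} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical gKdV equation III: exotic regimes}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015).
\bibitem{MP24} Y. Martel and D. Pilod, \emph{Finite point blowup for the critical generalized Korteweg-de Vries equation}, arXiv:2107.00268.
\bibitem{MP26} Y. Martel and D. Pilod, \emph{Continuum of finite point blowup rates for the critical generalized Korteweg-de Vries equation}, arXiv:2601.20801.
\bibitem{Me} F. Merle, \emph{Existence of blow-up solutions in the energy space for the critical generalized KdV equation}, J. Amer. Math. Soc. 14 (2001).
\bibitem{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994).
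\bibitem{Pr} J. Pr\"uss, \emph{On the spectrum of $C_0$-semigroups}, Trans. Amer. Math. Soc. 284 (1984).
\bibitem{We83} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\bibitem{We85} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).
\end{thebibliography}
\end{document}
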